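\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfb}{\mathbf{b}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\uc}{\operatorname{uc}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Var}{\operatorname{Var}}
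\newcommand{\defi}[1]{\textsf{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\title[Ulrich bundles of nearly optimal rank]{Ulrich bundles of nearly optimal rank for large multiples of any polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Coskun and Nuer constructed Ulrich bundles for all large multiples of an ample divisor on an integral Cohen--Macaulay complex projective variety and asked for bounds on the rank. We prove that on a smooth variety, and more generally on a local complete intersection, the rank can be prescribed in terms of the dimension $n$ alone. Let $\mu_{n-1}$ be the denominator of the Todd polynomial of degree $n-1$. For all large multiples of the polarization, every multiple of $\mu_{n-1}$ that is at least $n\,17^n\,n!$ is the rank of an Ulrich bundle. The divisibility condition is sharp: on a suitable normal complete intersection, $\mu_{n-1}$ divides the rank of every Ulrich bundle for infinitely many multiples of the hyperplane class. It follows that the largest asymptotic Ulrich complexity of a smooth $n$-fold is $(n!)^{1+o(1)}$. The bundles are direct images of general extensions on a cover of degree $n!$.
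\end{abstract}

\maketitle

\section{Introduction}

A smooth polarized complex variety need not carry an Ulrich bundle \cite{Anghel,Lopez}. Coskun and Nuer showed that it acquires one once the polarization is replaced by a large multiple \cite{CN}. We ask how small the rank of such a bundle can be. We work over an algebraically closed field of any characteristic.

\begin{definition}
Let $H$ be an ample Cartier divisor on an integral projective variety $X$ of dimension $n$. A vector bundle $E$ of positive rank is an \defi{Ulrich bundle} for $H$ if $E(-H),\dots,E(-nH)$ have no cohomology. The \defi{Ulrich complexity} $\uc(X,H)$ is the least rank of such a bundle.
\end{definition}

The rank governs the strength of the applications. For instance, it is the power of the Chow form that the bundle expresses as a determinant \cite[Theorem~0.3]{ES03}. Curves have Ulrich line bundles. On a smooth surface there are Ulrich bundles of rank two for $mH$ when $m\gg0$, by Coskun and Huizenga \cite[Theorem~4.3]{CH} over $\mathbb C$ and by Pine \cite{Pine} in positive characteristic. On $\PP^n$ there is an Ulrich bundle of rank $n!$ for every $\OO(m)$ \cite{ES09,Beauville}, and if $n!$ divides $m$, then $n!$ divides the rank of every Ulrich bundle \cite[Corollary~5.3]{ES03}. See \cite{FP,LR} for more on the ranks that occur on Veronese varieties.

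In arbitrary dimension, Pine obtains weakly Ulrich bundles of rank $n!$ on smooth varieties for large multiples of a very ample divisor \cite[Theorem~1.3]{Pine}. The theorem of Coskun and Nuer \cite[Theorem~1.2]{CN} gives Ulrich bundles for $mH$, $m\gg0$, on every integral Cohen--Macaulay complex projective variety. The ranks of their bundles depend on $X$ and grow with $m$, and they pose the problem of bounding the rank \cite[Problem~1.11(2)]{CN}.

Our main theorem gives ranks that depend only on the dimension. For $d\ge0$, set
\[
 \mu_d=\prod_{p\text{ prime}}p^{\lfloor d/(p-1)\rfloor}.
\]
These are the denominators $1,2,12,24,720,1440,\dots$ of the Todd polynomials \cite[Lemma~1.7.3]{Hirzebruch}. The number $\mu_{n-1}$ is a multiple of $n!$ and is at most $3^nn!$ (Lemma~\ref{lem-mu}).

\begin{theorem}\label{thm-main}
Let $X$ be an integral projective variety of dimension $n\ge2$ and let $H$ be an ample Cartier divisor on $X$.
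\begin{enumerate}
\item Suppose that $X$ is smooth or, more generally, a local complete intersection. There is an integer $m_0$ such that $X$ has an Ulrich bundle of rank $r$ for $mH$ whenever
\[
 m\ge m_0,\qquad \mu_{n-1}\mid r\qquad\text{and}\qquad r\ge n\,17^n\,n!.
\]
\item If $X$ is only Cohen--Macaulay, the same holds with $\mu_{n-1}$ replaced by a positive integer depending on $(X,H)$.
\end{enumerate}
\end{theorem}

Part (2) is a by-product of the proof of part (1), and it contains the existence theorem of \cite{CN}. The cases of surfaces and of projective space suggest that rank $n!$ might always suffice in part (1). This is false. The Todd denominator is the correct modulus.

\begin{theorem}\label{thm-sharp}
For every $n\ge2$, there are an integer $N$ and a normal complete intersection $X\subset\PP^N$ of dimension $n$ such that, whenever $N$ divides $m$, the rank of every Ulrich bundle for $\OO_X(m)$ is divisible by $\mu_{n-1}$.
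\end{theorem}

Divisibility and $K$-theoretic obstructions for Ulrich ranks are also studied in the recent preprints \cite{Kobs,CIbound}. The two theorems together determine all large ranks that occur universally, as well as the growth of the smallest one.

\begin{corollary}\label{cor-universal}
Let $n\ge2$.
\begin{enumerate}
\item An integer $r\ge n\,17^n\,n!$ is the rank of an Ulrich bundle for all large multiples of every polarization on every integral projective local complete intersection of dimension $n$ if and only if $\mu_{n-1}$ divides $r$.
\item Let $u(n)$ be the supremum of $\limsup_{m\to\infty}\uc(X,mH)$ over all smooth polarized $n$-folds $(X,H)$. Then
\[
 n!\le u(n)\le(n+1)\,17^n\,n!.
\]
In particular, $u(n)=(n!)^{1+o(1)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) combines Theorems~\ref{thm-main} and~\ref{thm-sharp}. In part (2), the lower bound comes from $\PP^n$, and the upper bound follows from Theorem~\ref{thm-main} and $\mu_{n-1}\le3^nn!$.
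\end{proof}

\begin{example}[Cohen--Macaulay singularities]
The dependence on $(X,H)$ in Theorem~\ref{thm-main}(2) cannot be removed. Let $X$ be the $n$-dimensional cone over a rational normal curve of degree $d$, which is normal and Cohen--Macaulay. Let $E$ be an Ulrich bundle of rank $r$ for $\OO_X(m)$, and let $C\cong\PP^1$ be a general linear curve section. The hyperplane class is a sum of $d$ algebraically equivalent rulings, so $d$ divides $\deg E|_C$. Taking $n-1$ differences of the Hilbert polynomial \eqref{eq-ulrichpoly} of $E$ gives
\[
 \deg E|_C+r=\chi(E|_C)=\tfrac12rd\bigl((n+1)m-n+1\bigr).
\]
Hence $d$ divides $2r$, for every $m$.
\end{example}

\begin{remark}
For smooth varieties we do not prove a lower bound better than $n!$, but rank $n!$ should fail there as well. Let $X\subset\PP^4$ be a smooth complex hypersurface of even degree $d$. By Riemann--Roch, an Ulrich bundle $E$ of rank $6$ for any $\OO_X(m)$ satisfies
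\[
 c_2(E)\cdot H\equiv\tfrac12\bigl(K_X^2+c_2(X)\bigr)\cdot H=\tfrac d2(2d^2-15d+35)\equiv\tfrac d2\pmod d.
\]
If $X$ is very general and $d\ge6$, this would contradict the conjecture of Griffiths and Harris that $d$ divides the degree of every curve on $X$ \cite{GH}.
\end{remark}

We give no estimate for $m_0$, and we have not tried to optimize the constant $17$. Our method does not reach the following range of ranks.

\begin{problem}
Does Theorem~\ref{thm-main}(1) hold for the multiples of $\mu_{n-1}$ below $n\,17^n\,n!$, and in particular for $r=\mu_{n-1}$?
\end{problem}

\subsection*{The strategy of the proof}
From \cite{CN} we take the general plan: work on a finite flat cover, fix a residue class of $m$, and reduce the Ulrich condition to the invertibility of $n$ linear maps on cohomology that depend on one vector space of parameters. The cover, the presentation and the proof of invertibility are different.

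Let $P=(\PP^1)^n$, and let $Y$ be the fiber product of a finite map $X\to\PP^n$ and the symmetrization map $P\to\PP^n$. The projection $f:Y\to X$ has degree $n!$. Direct images of line bundles on $P$ were used by Eisenbud and Schreyer \cite{ES09}, and their pullbacks to $X$ by Iyengar, Ma and Walker \cite{IMW} and by Pine \cite{Pine}. Our bundle is $f_*E$ for a general extension
\begin{equation}\label{eq-extension}
 0\longrightarrow\OO_Y(\bfa)\longrightarrow E\longrightarrow F(\bfb^0)\oplus\bigoplus_{\alpha=1}^{R-1}\OO_Y(\bfb^\alpha)\longrightarrow0.
\end{equation}
Here $M$ is roughly proportional to $m$, the multidegrees $\bfb^\alpha$ lie slightly above $(M,2M,\dots,nM)$, and $\bfa$ lies slightly below the cyclic permutation $(2M,\dots,nM,M)$.

The sheaf $F$ corrects the Hilbert polynomial modulo a lattice. To construct it, we choose $X\to\PP^n$ so that cycles of codimension $d$ representing the Chern classes of $X$ lift to $Y$ with degree $(n-d)!$ (Proposition~\ref{prop-cover}). The multidegrees then correct the Hilbert polynomial exactly (Proposition~\ref{prop-numerical}).

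The cyclic permutation does not affect the Hilbert polynomial, but it creates a space of extensions of dimension of order $M^n$. The cohomology groups to be cancelled have dimension $o(M^n)$. This surplus of parameters replaces the large direct sums that the noncommutative rank criterion requires in \cite{CN}. We show that subspaces of cohomology grow under multiplication, even when a small fraction of the multipliers is discarded (\S\ref{sec-growth}). A tangent space computation then shows that the general connecting map is invertible (\S\ref{sec-extension}). Theorem~\ref{thm-sharp} is proved in \S\ref{sec-sharp}.

\section{Setup and preliminaries}\label{sec-prelim}
This section fixes notation and collects the elementary facts we need. Until \S\ref{sec-sharp}, $X$ is an integral Cohen--Macaulay projective variety of dimension $n\ge2$ with an ample Cartier divisor $H$.

\begin{notation}
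We write $K^0$ for the Grothendieck ring of vector bundles and $\chi_E(t)=\chi(E(tH))$ for the Hilbert polynomial of a sheaf or class $E$ on $X$. Put
\begin{equation}\label{eq-todd}
 \td(x)=\frac{x}{1-\exp(-x)}=\sum_{d\ge0}\frac{y^d}{d+1},\qquad y=1-\exp(-x).
\end{equation}
An Ulrich bundle of rank $r$ for $mH$ has Hilbert polynomial
\begin{equation}\label{eq-ulrichpoly}
 \Pi_{r,m}(t)=\frac{rH^n}{n!}\prod_{j=1}^n(t+jm)=r\int_X\exp(tH)\td(mH)^{n+1}.
\end{equation}
The second equality is the Riemann--Roch formula for $\PP^n$, rescaled by $m$.
\end{notation}

If $X$ is a local complete intersection, it has a virtual tangent bundle $T_X\in K^0(X)$, the difference between the ambient tangent bundle and the normal bundle of a projective embedding. By \cite[Corollary~18.3.1]{Fulton},
\begin{equation}\label{eq-RR}
 \chi_E(t)=\int_X\ch(E)\exp(tH)\td(T_X)\qquad\text{for }E\in K^0(X).
\end{equation}

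\begin{lemma}\label{lem-mu}
We have $\mu_a\mu_b\mid\mu_{a+b}$, and for $j\ge1$ we have $j!\mid\mu_{j-1}$ and $\mu_{j-1}\le3^jj!$.
\end{lemma}

\begin{proof}
The first claim is clear. Let $s$ be the sum of the base-$p$ digits of $j$. By Legendre's formula, $v_p(j!)=(j-s)/(p-1)$. Hence $v_p(\mu_{j-1}/j!)=\lfloor(s-1)/(p-1)\rfloor$, which lies between $0$ and $\lfloor\log_pj\rfloor$. Thus $\mu_{j-1}/j!$ is an integer dividing $\operatorname{lcm}(1,\dots,j)$, and the latter is less than $3^j$ \cite{Hanson}.
\end{proof}

\begin{notation}
Let $P=(\PP^1)^n$, let $\bfe_1,\dots,\bfe_n$ be the standard basis of $\ZZ^n=\operatorname{Pic}P$, and let $\one=\sum\bfe_j$. View $\PP^n$ as the space of effective divisors of degree $n$ on $\PP^1$. The sum map $\rho:P\to\PP^n$ is finite flat of degree $n!$, and $\rho^*\OO(1)=\OO(\one)$. The Hilbert polynomial of $\rho_*\OO(z-\one)$ is
\[
 Q_z(t)=\prod_{j=1}^n(t+z_j).
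\]
For $z\in\ZZ^n$ with nonzero coordinates, let $\iota(z)$ be the number of negative coordinates. For a sheaf $G$ on $P$, or on a scheme finite over $P$, set
\[
 \HH(G,z)=H^{\iota(z)}(G(z)).
\]
The space $\HH(\OO_P,z)$ has a basis of Laurent monomials indexed by the box $\Delta(z)=\prod_j\Delta(z_j)$, where $\Delta(z_j)$ is the integer interval $[0,z_j]$ if $z_j>0$ and $[z_j+1,-1]$ if $z_j<0$. We say that $z$ is \defi{large} if $\min_j|z_j|$ is sufficiently large.
\end{notation}

\begin{lemma}\label{lem-purity}
Let $\cV$ be a vector bundle on $P$. For large $z$, the cohomology of $\cV(z)$ is concentrated in degree $\iota(z)$, and
\[
 \dim\HH(\cV,z)=(1+o(1))\rk(\cV)\,|\Delta(z)|\qquad\text{as }\min_j|z_j|\to\infty.
\]
In particular, $\HH(-,z)$ is exact on a given short exact sequence of vector bundles when $z$ is large.
\end{lemma}

\begin{proof}
For sums of line bundles the vanishing is the K\"unneth formula. Resolve $\cV$ on the left by such sums. For large $z$ and $k>\iota(z)$, the connecting maps embed $H^k(\cV(z))$ in the cohomology of degree $k+n$ of the twisted $n$th syzygy, which is zero. Serre duality gives the vanishing for $k<\iota(z)$. Finally, $\chi(\cV(z))$ has degree at most one in each $z_j$, and its top term is $\rk(\cV)\prod_j z_j$.
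\end{proof}

\begin{definition}
A pair $(z,w)$ is \defi{compatible} if, for each $j$, one of the numbers $z_j$, $w_j$, $-z_j-w_j$ is negative and the other two are positive.
\end{definition}

For a compatible pair, $\iota(z+w)=\iota(z)+\iota(w)$, so there is a cup product
\[
 \HH(\OO,w)\otimes\HH(G,z)\longrightarrow\HH(G,z+w).
\]
We write $TK$ for the span of the products of elements of two subspaces $T$ and $K$. For $G=\OO_P$, the product of the monomials with exponents $k$ and $l$ is, up to sign, the monomial with exponent $k+l$ if $k+l\in\Delta(z+w)$, and it is zero otherwise.

\section{Construction of the cover $Y$ and the sheaf $F$}\label{sec-cover}
Here we choose a projection adapted to the Chern classes of $X$ and use it to solve the congruences imposed by the Hilbert polynomial.

\begin{notation}
Let $\pi:X\to\PP^n$ be a morphism with $\pi^*\OO(1)=\OO_X(qH)$, where $q\ge1$. It is finite of degree $e=q^nH^n$, and it is flat because $X$ is Cohen--Macaulay. Put $Y=X\times_{\PP^n}P$, with projections $f:Y\to X$ and $g:Y\to P$. They are finite flat of degrees $n!$ and $e$, and $f^*\OO_X(qH)=\OO_Y(\one)$. Let $\Lambda\subset\QQ[t]$ be the group generated by the Hilbert polynomials of the bundles $f_*\OO_Y(z)=\pi^*\rho_*\OO(z)$ for $z\in\ZZ^n$.
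\end{notation}

The scheme $Y$ is Cohen--Macaulay of pure dimension $n$. It is locally defined in $X\times P$ by $n$ equations, which therefore form a regular sequence. In particular, $Y$ is Gorenstein if $X$ is a local complete intersection.

\begin{proposition}\label{prop-cover}
One can choose $q$ and $\pi$ with the following properties.
\begin{enumerate}
\item The curve $Y_1=g^{-1}(\{0\}^{n-1}\times\PP^1)$ is integral.
\item Suppose that $X$ is a local complete intersection. For every multiple $r$ of $\mu_{n-1}$ and every $m\ge1$, there is a coherent sheaf $F$ on $Y$ such that $\Pi_{r,m}-\chi_{f_*F}\in\Lambda$ and $f_*F$ is locally free of rank $n!\,r_F$, where $r_F$ is an integer with $0\le r_F\le n(n+1+17^n/2)$.
\end{enumerate}
\end{proposition}

\subsection{Cycles representing the Todd class}
In this subsection $X$ is a local complete intersection. Take the globally generated bundles given by two consecutive large multiples of $H$ and a large twist of the normal bundle of an embedding by a multiple of $H$. They define a map $\varphi:X\to\GG$ to a product of three Grassmannians, and the image of $K^0(\GG)$ contains $T_X$ and all $\OO_X(mH)$.

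A \defi{special Schubert variety} of codimension $a$ in $\GG$ is the locus where $\rk\mathcal Q-a+1$ independent sections of one of the universal quotients $\mathcal Q$ become dependent. The corank is $c$ on a locus that is empty or of codimension $c(c+a-1)$. A \defi{Schubert monomial} $\sigma\in K^0(\GG)$ is a product of structure sheaves of special Schubert varieties. Its degree $|\sigma|$ is the sum of their codimensions.

\begin{lemma}\label{lem-todd}
For every $\xi\in K^0(\GG)$, the class $\td(\xi)$ is an integer combination of the classes $\ch(\sigma)/\mu_{|\sigma|}$, where $\sigma$ runs over the Schubert monomials.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-mu}, these combinations form a ring $\mathcal R$. Its elements with constant term $1$ are units, so we may assume that $\xi$ is a vector bundle.

The structure sheaves of Schubert varieties form a basis of $K^0(\GG)$. Hence the lowest nonzero term of $\ch(\zeta)$ is an integral cycle class for every $\zeta\in K^0(\GG)$. The special Schubert classes generate the Chow ring, so we can remove the lowest terms one degree at a time by subtracting Schubert monomials. Thus, if $\ch(\zeta)$ vanishes in degrees less than $d$, then $\zeta$ is an integer combination of monomials of degree at least $d$, and $\ch(\zeta)/\mu_d\in\mathcal R$.

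Let $x_l$ be the Chern roots of $\xi$ and let $y_l=1-\exp(-x_l)$. By \eqref{eq-todd} and Lemma~\ref{lem-mu}, $\td(\xi)=\sum_dS_d/\mu_d$, where $S_d$ is a symmetric form of degree $d$ in the $y_l$ with integer coefficients. Each $S_d$ is the Chern character of an integer polynomial in the exterior powers of $\xi^\vee$, and it vanishes in degrees less than $d$. Hence $\td(\xi)\in\mathcal R$.
\end{proof}

For each Schubert monomial $\sigma$ with $1\le|\sigma|\le n-1$, choose $n!$ subschemes of $X$, each the preimage of an intersection of general translates of the factors of $\sigma$. All translates are chosen independently. Discard the empty subschemes, and add $n!$ smooth points of $X$ lying on none of the others. Call the resulting finite collection $\cZ$.

\begin{lemma}\label{lem-cycles}
A subscheme $Z$ attached to $\sigma$ is empty or Cohen--Macaulay of pure codimension $|\sigma|$, and $\OO_Z$ has a locally free resolution of length $|\sigma|$ with class $\varphi^*\sigma$. At every closed point of $X$, the sum of all Betti numbers of $\bigoplus_{Z\in\cZ}\OO_Z$ is at most $3^n$.
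\end{lemma}

\begin{proof}
By the dimension statement in Kleiman's theorem \cite[Theorem~2(i)]{Kleiman}, which holds in every characteristic, each intersection of translated corank loci has a preimage that is empty or of the expected codimension. The Eagon--Northcott complex resolves a degeneracy locus of the expected codimension in a Cohen--Macaulay scheme \cite[Theorem~A2.10]{Eisenbud}. By induction on the number of factors, the tensor product of the pulled back Eagon--Northcott complexes resolves $\OO_Z$. This proves the first claim.

Near a point of corank $c\ge1$, a translate of codimension $a$ is defined by the maximal minors of a $c\times s$ matrix, where $s=c+a-1$. The Eagon--Northcott complex of this matrix has total rank
\[
 1+\sum_{l=0}^{a-1}\binom{s}{c+l}\binom{c+l-1}{l}\le\sum_k\binom sk2^k=3^s.
\]
Summing over all translates whose preimages pass through a given point, we have $\sum s\le\sum cs\le n$. Since $3^s+3^{s'}\le3^{s+s'}$ for $s,s'\ge1$, the bound follows. At the additional smooth points the sum of the Betti numbers is $2^n$.
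\end{proof}

\subsection{The projection}
If $X$ is not a local complete intersection, put $\cZ=\varnothing$.

\begin{proof}[Proof of Proposition~\ref{prop-cover}]
{\bf Step 1.} We choose $\pi$. For $1\le l\le n+1$, let $\mathcal I_l$ be the intersection of the ideals of the members of $\cZ$ of codimension at least $l$. Fix a smooth point $x_0$ outside all members of $\cZ$. Let $q$ be a multiple of $(n!)^2$ so large that each $\mathcal I_l(qH)$ is globally generated and its sections generate $1$-jets at $x_0$. Choose general sections $s_l$ of $\mathcal I_l(qH)$ in turn. The base locus of the $l$th system has codimension at least $l$, so it contains no component of $V(s_1,\dots,s_{l-1})$. Hence $s_1,\dots,s_{n+1}$ define a morphism $\pi:X\to\PP^n$, and $\pi$ is \'etale at $x_0$. Let $L_d\subset\PP^n$ be the subspace where the first $d$ coordinates vanish. Each $Z\in\cZ$ of codimension $d$ is a subscheme of $\pi^{-1}(L_d)$.

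The preimage of a general line $L\subset\PP^n$ is irreducible by Bertini's theorem \cite[Th\'eor\`eme~6.10]{Jouanolou}. It is generically reduced and Cohen--Macaulay, hence integral. Since $L$ misses $L_2$, there is a basis $v_0,\dots,v_n$ with $L_d=\PP\langle v_0,\dots,v_{n-d}\rangle$ and $L=\PP\langle v_{n-1},v_n\rangle$. Identify $v_k$ with the $k$th power of the affine coordinate on $\PP^1$. Then $\rho$ maps $\{0\}^{n-1}\times\PP^1$ isomorphically onto $L$, which proves (1). Moreover, $\rho$ restricts to a finite flat map
\[
 P_d=\{\infty\}^d\times(\PP^1)^{n-d}\longrightarrow L_d
\]
of degree $(n-d)!$. For $Z\in\cZ$ of codimension $d$, put $\widetilde Z=Z\times_{L_d}P_d\subset Y$.

{\bf Step 2.} From now on $X$ is a local complete intersection. We compute Hilbert polynomials modulo $n!\,\Gamma$, where $\Gamma=\{\chi_V: V\in K^0(X)\}$. The operator $\nabla Q(t)=Q(t)-Q(t-1)$ preserves $\Gamma$, and $\nabla^{n+1}=0$ on $\Gamma$. Multiplication by $1-[\OO_X(-qH)]$ acts as $1-(1-\nabla)^q$. This operator lies in $n!\,\nabla\,\ZZ[\nabla]$, because $n!$ divides $\binom qk=\frac qk\binom{q-1}{k-1}$ for $1\le k\le n$. The class of a bundle on a projective space is its rank plus an integer combination of positive powers of $1-[\OO(-1)]$. Apply this to $\rho_*\OO_{P_d}$ and $\rho_*\OO_P$. For $Z\in\cZ$ of codimension $d$ and $V\in K^0(X)$, we get
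\begin{equation}\label{eq-lifts}
 \chi_{f_*\OO_{\widetilde Z}}\equiv(n-d)!\,\chi_{\OO_Z}\pmod{n!\,\Gamma},\qquad \chi_{f_*f^*V}=n!\,\varepsilon\,\chi_V,
\end{equation}
where $\varepsilon\in1+\nabla\ZZ[\nabla]$ is an automorphism of $\Gamma$.

Choose $\xi\in K^0(\GG)$ with $\varphi^*\xi=(n+1)[\OO_X(mH)]-T_X$. By \eqref{eq-ulrichpoly}, \eqref{eq-RR} and Lemma~\ref{lem-todd},
\[
 \Pi_{r,m}=\sum_\sigma a_\sigma\frac{r}{\mu_{|\sigma|}}\,\chi_{\varphi^*\sigma},\qquad a_\sigma\in\ZZ.
\]
For $d\le n-1$, Lemma~\ref{lem-mu} shows that $(n-d)!\,\mu_d$ divides $\mu_{n-1}$. So the coefficient of a monomial of degree $d\le n-1$ is a multiple of $(n-d)!$. The monomials of degree at least $n$ contribute a constant. This constant is an integer, since $\Pi_{r,m}$ and all the other terms are integer-valued. It is therefore a multiple of the Hilbert polynomial of a smooth point.

The collection $\cZ$ contains $n!$ smooth points and $n!$ representatives of each monomial of degree $1,\dots,n-1$ with nonzero pullback. We can thus realize any residues of these coefficients modulo $n!\,\Gamma$. By \eqref{eq-lifts}, there are a subcollection $\cZ'\subset\cZ$ and a class $V\in K^0(X)$ such that
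\begin{equation}\label{eq-congruence}
 \Pi_{r,m}=(-1)^n\chi_{f_*\cM}+\chi_{f_*f^*V},\qquad\cM=\bigoplus_{Z\in\cZ'}\OO_{\widetilde Z}.
\end{equation}

{\bf Step 3.} We bound the Betti numbers $\beta_j$ of $\cM$ over $\OO_Y$ at a closed point. Each $\widetilde Z$ is locally defined by $n$ equations in the Cohen--Macaulay scheme $Z\times P$, in which it has codimension $n$. Dividing a module by a nonzerodivisor at most doubles the sum of its Betti numbers. By Lemma~\ref{lem-cycles}, the Betti numbers of $\cM$ over $\OO_{X\times P}$ have sum at most $6^n$.

If $A'$ is the quotient of a local ring $A$ by a nonzerodivisor, the change of rings sequence $\Tor^A_j\to\Tor^{A'}_j\to\Tor^{A'}_{j-2}$ bounds the Poincar\'e series of an $A'$-module, coefficient by coefficient, by $(1-t^2)^{-1}$ times its series over $A$. Using this $n$ times, we find for $j\le n$ that
\[
 \beta_j\le6^n\binom{n-1+\lfloor j/2\rfloor}{n-1}\le6^n\,2^{3n/2-1}\le17^n/2.
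\]

{\bf Step 4.} We construct $F$. A globally generated sheaf on $Y$ whose fibers have dimension at most $b$ is generated by $b+n$ general sections, since failure at a given point has codimension greater than $n$. Starting with $\cM_0=\cM$, we obtain exact sequences
\[
 0\to\cM_{j+1}\to\OO_Y(-l_j\one)^{\oplus r_j}\to\cM_j\to0\qquad(0\le j<n).
\]
The fibers of $\cM_j$ have dimension at most $\beta_j+r_{j-1}$, where $r_{-1}=0$. So we may take $r_j\le(j+1)(n+17^n/2)$. Each $f_*\OO_{\widetilde Z}$ is a vector bundle on $Z$, so $f_*\cM$ is a torsion sheaf of projective dimension at most $n$ on $X$. Consequently $f_*\cM_n$ is locally free, its rank is a multiple of $n!$ and is at most $n!\,r_{n-1}$, and $\chi_{f_*\cM_n}\equiv(-1)^n\chi_{f_*\cM}$ modulo $\Lambda$.

Modulo the span of the classes $\OO_X(lqH)$, the class $V$ is represented by a vector bundle $V'$ of rank at most $n$. Indeed, the negative of a bundle is represented by the kernel of a surjection onto it from a sum of such line bundles, and a bundle of rank greater than $n$ has $\OO_X(-lqH)$ as a subbundle for $l\gg0$. Since $f^*\OO_X(lqH)=\OO_Y(l\one)$, replacing $V$ by $V'$ changes the right side of \eqref{eq-congruence} by an element of $\Lambda$. The sheaf $F=\cM_n\oplus f^*V'$ has the required properties.
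\end{proof}

\begin{remark}\label{rem-embedF}
The sheaf $F$ is maximal Cohen--Macaulay on the Gorenstein scheme $Y$. Dualizing a surjection $\OO_Y(-c\one)^{\oplus h}\to F^\vee$ gives an inclusion $F\subset\OO_Y(c\one)^{\oplus h}$ with maximal Cohen--Macaulay cokernel. After tensoring with any line bundle and applying $g_*$, this becomes an inclusion of vector bundles on $P$ with locally free cokernel.
\end{remark}

\section{Choosing the multidegrees to obtain the Ulrich Hilbert polynomial}\label{sec-numerical}
Fix $\pi$ as in Proposition~\ref{prop-cover}. We now choose the terms of \eqref{eq-extension}. The integer $M$ will tend to infinity, and we put
\[
 \theta=\lfloor M/\log M\rfloor,\qquad\bfb=(M,2M,\dots,nM)+\theta\one.
\]
For a polynomial $Q$ of degree less than $n$, let $\|Q\|$ be the maximum of $|Q(t)|/M^{n-1}$ on the interval $|t|\le(n+1)M$.

\begin{lemma}\label{lem-waring}
Fix $R\ge2n3^n$. Let $Q\in\ZZ[t]$ depend on $M$, and suppose that $Q-R\prod_j(t+jM)$ has degree less than $n$ and norm $o(\theta)$. For $M\gg0$, there are $z^1,\dots,z^R\in\ZZ^n$ such that $Q=\sum_\alpha Q_{z^\alpha}$, where $z^R=\bfb-R\theta\one$ and $z^\alpha=\bfb+o(\theta)$ for $\alpha<R$.
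\end{lemma}

\begin{proof}
Begin with $z^\alpha=\bfb$ for all $\alpha<R$. The terms linear in $\theta$ cancel in $\sum Q_{z^\alpha}$, so the error $Q-\sum Q_{z^\alpha}$ has norm $o(\theta)+O(\theta^2/M)=o(\theta)$. By Lagrange interpolation, the error equals $\sum_jx_jQ_{\bfb}/(t+\bfb_j)$ with $x_j=o(\theta)$. Replace $n$ copies of $\bfb$ by the vectors $\bfb+\lfloor x_j\rfloor\bfe_j$. The new error lies in $\ZZ[t]$ and has norm $O(1)$. By Newton interpolation, it equals
\[
 \sum_{l=1}^nc_l\prod_{j>l}(t+\bfb_j),\qquad c_l\in\ZZ,\quad c_l=O(M^{l-1}).
\]
Expanding $c_l$ in base $\lfloor M^{1-1/(2n)}\rfloor$ writes it as a sum of $l$ products $s_1\cdots s_l$ of integers of size $o(\theta)$.

For each such product, take $3^l$ unused copies of $\bfb$ and replace them by the vectors $z(\epsilon)=\bfb+\sum_{j\le l}\epsilon_js_j\bfe_j$ with $\epsilon\in\{-1,0,1\}^l$. The sum of the polynomials does not change, because $Q_z$ is affine in each $z_j$. Next consider the indices $\epsilon\in\{0,1\}^l$. Replace the $2^{l-1}$ vectors whose index has an odd number of zeros by second copies of the $2^{l-1}$ vectors whose index has an even number of zeros. This adds
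\[
 \sum_{\epsilon\in\{0,1\}^l}(-1)^{l-\sum\epsilon_j}Q_{z(\epsilon)}=s_1\cdots s_l\prod_{j>l}(t+\bfb_j)
\]
to the sum. In this way we remove the whole error, using $n+\sum_ll3^l\le R-1$ copies of $\bfb$.
\end{proof}

Let $\Phi$ be the linear map that sends the Hilbert polynomial of a class in $K^0(\PP^n)_\QQ$ to the Hilbert polynomial of its pullback to $X$. Evaluating it on linear subspaces shows that
\begin{equation}\label{eq-Phi}
 \Phi(t^j)=e\,(t/q)^j+\text{terms of lower degree}\qquad(0\le j\le n).
\end{equation}
The $Q_z$ generate $\ZZ[t]_{\le n}$, so $\Lambda=\Phi(\ZZ[t]_{\le n})$. Thus $\Lambda$ has finite index $\nu$ in the group $\Lambda'$ of integer-valued polynomials of degree at most $n$.

\begin{notation}\label{not-residue}
Put $\ell=n!\,\nu$. Fix an integer $r\ge n\,17^n\,n!$ that is divisible by $\mu_{n-1}$ if $X$ is a local complete intersection, and by $\ell$ otherwise. Fix $\bar m\in\{1,\dots,q\ell\}$, and let $m=qM+\bar m$, where $M$ runs through the multiples of $\ell$. In the first case, let $F$ be the sheaf given by Proposition~\ref{prop-cover} for $r$ and $\bar m$. In the second case, let $F=0$ and $r_F=0$. In both cases $\Pi_{r,\bar m}-\chi_{f_*F}\in\Lambda$. Set
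\[
 R=\frac r{n!}-r_F\ge n\Bigl(\frac{17^n}2-n-1\Bigr)\ge2n3^n.
\]
\end{notation}

\begin{proposition}\label{prop-numerical}
Put $\theta_0=\ell\lfloor\sqrt M\rfloor$ and
\begin{align*}
 \bfb^0&=(M,2M,\dots,nM)+\theta_0\one,\\
 \bfa&=(2M,\dots,nM,M)-((R-1)\theta+1)\one.
\end{align*}
For $M\gg0$, there are multidegrees $\bfb^\alpha=\bfb+o(\theta)$, $1\le\alpha<R$, such that for every extension \eqref{eq-extension} the sheaf $f_*E$ is locally free of rank $r$ with Hilbert polynomial $\Pi_{r,m}$.
\end{proposition}

\begin{proof}
A polynomial map $\ZZ\to\Lambda'$ of degree at most $n$ is periodic modulo $\Lambda$ with period $\ell$, by Newton's formula and the fact that $\nu$ divides $\binom\ell k$ for $1\le k\le n$. Apply this to $\Pi_{r,m}$ as a function of $m$, and to $\chi_{f_*F(z)}$ as a function of each $z_j$. We get
\[
 \Pi_{r,m}-\chi_{f_*F(\bfb^0)}=\Phi(Q)\qquad\text{with }Q\in\ZZ[t]_{\le n}.
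\]
The bundle $g_*F$ has rank $er_F$. Hence the left side, evaluated at $qt$, is a polynomial of total degree $n$ in $(t,M,\theta_0)$ whose part of degree $n$ is $e$ times
\[
 \frac r{n!}\prod_j(t+jM)-r_F\prod_j(t+jM+\theta_0).
\]
By \eqref{eq-Phi}, $Q$ differs from this expression by a fixed polynomial of total degree less than $n$. So $Q-R\prod_j(t+jM)$ has degree less than $n$ and norm $O(\theta_0)=o(\theta)$. Take the vectors $z^\alpha$ of Lemma~\ref{lem-waring}, and set $\bfb^\alpha=z^\alpha-\one$ for $\alpha<R$. The vector $\bfa$ is a permutation of $z^R-\one$, and $Q_z$ is symmetric in $z$. Therefore the direct images of the $R$ line bundles in \eqref{eq-extension} have total Hilbert polynomial $\Phi(Q)$, and $f_*E$ has Hilbert polynomial $\Pi_{r,m}$. It is an extension of vector bundles of total rank $n!(R+r_F)=r$.
\end{proof}

\section{Growth of subspaces of cohomology under multiplication}\label{sec-growth}
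We prove two estimates for cup products. The \defi{density} $\delta(K)$ of a subspace $K\subset\HH(G,z)$ is $\dim K/\dim\HH(G,z)$. The density of a subset of a box is defined in the same way. In this section, $o(1)$ denotes a quantity that tends to zero as the multidegrees involved become large, uniformly in all subspaces.

We will twice use the following reduction to monomials. Order $\ZZ^n$ lexicographically. For $K\subset\HH(\OO_P,z)$, let $J(K)\subset\Delta(z)$ be the set of leading exponents of nonzero elements of $K$. Then $|J(K)|=\dim K$. If $(z,w)$ is compatible and $T\subset\HH(\OO_P,w)$, then
\begin{equation}\label{eq-leading}
 J(TK)\supset(J(K)+J(T))\cap\Delta(z+w).
\end{equation}
Given a nonzero vector bundle $\cV$ on $P$, fix an inclusion $\cV\subset\OO(c\one)^{\oplus h}$ with locally free cokernel. By Lemma~\ref{lem-purity}, it embeds $\HH(\cV,z)$ in $\HH(\OO_P,z+c\one)^{\oplus h}$ for large $z$. Filtering by the summands, a subspace $K\subset\HH(\cV,z)$ has graded pieces $K_1,\dots,K_h\subset\HH(\OO_P,z+c\one)$, and
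\begin{equation}\label{eq-pieces}
 \sum_l\delta(K_l)=(1+o(1))\rk(\cV)\,\delta(K),\qquad(TK)_l\supset TK_l.
\end{equation}

\subsection{Multiplication by a subspace}
The first estimate says that little density is lost if most multipliers are available.

\begin{lemma}\label{lem-robust}
Let $\cV\ne0$ be a vector bundle on $P$. There is a constant $C$ with the following property. If $(z,w)$ is compatible and $z$, $w$, $z+w$ are large, then all subspaces $K\subset\HH(\cV,z)$ and $T\subset\HH(\OO_P,w)$ satisfy
\[
 \delta(K)\le(1+o(1))\,\delta(TK)+C(1-\delta(T)).
\]
\end{lemma}

\begin{proof}
By \eqref{eq-pieces}, it suffices to prove that $\delta(TK)\ge\delta(K)+\delta(T)-1$ when $\cV=\OO_P$. By \eqref{eq-leading}, this holds if there is a random pair $(k,l)$ such that $k$, $l$ and $k+l$ are uniformly distributed on $\Delta(z)$, $\Delta(w)$ and $\Delta(z+w)$. We construct the pair one coordinate at a time.

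Suppose that $z_j,w_j>0$. We use P\'olya's classical distribution. Choose the bias of a coin uniformly in $[0,1]$ and toss it $z_j+w_j$ times. Let $k_j$ and $l_j$ count the heads among the first $z_j$ and the last $w_j$ tosses. Since $\int_0^1\binom abx^b(1-x)^{a-b}\,dx=1/(a+1)$, the variables $k_j$, $l_j$ and $k_j+l_j$ are uniform. If $z_j<0$, apply the same construction to the pair $(-1-k_j-l_j,\,l_j)$, which ranges over $[0,-z_j-w_j-2]\times[0,w_j]$ and has sum $-1-k_j$. The case $w_j<0$ is symmetric.
\end{proof}

\subsection{Multiplication by all sections on $Y$}
The second estimate gives a strict gain. We begin with its combinatorial form.

\begin{lemma}\label{lem-boxes}
Let $0<\kappa\le1$. For $1\le j\le n$, let $I_j$ be a finite interval of integers and let $s_j\ge\kappa|I_j|$ be an integer. Let $I_j'$ be either the union or the intersection of the translates $I_j+l$ for $0\le l\le s_j$, and assume that $I_j'\ne\varnothing$. If $J\subset\prod I_j$ has density $x$, then the density of $J'=(J+\prod[0,s_j])\cap\prod I_j'$ in $\prod I'_j$ is at least
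\[
 \phi(x)=x+\frac\kappa3\,x(1-x).
\]
\end{lemma}

\begin{proof}
Let $n=1$ and $J\ne\varnothing$. In the case of the union, $|J'|\ge|J|+s_1$ and $|I_1'|=|I_1|+s_1$. In the case of the intersection, $|I_1'|=|I_1|-s_1$. If $J'\ne I_1'$, then $(I_1'\setminus J')-[0,s_1]$ is a subset of $I_1\setminus J$ with at least $|I_1'\setminus J'|+s_1$ elements, so $|J'|\ge|J|$. In all cases $J'$ has density at least $x+\frac\kappa2x(1-x)$.

For $n>1$, let $x(k)$ be the density of the slice of $J$ over $k\in I_1$, and put $\psi(k)=\phi(x(k))\in[0,1]$. By induction, the slice of $J'$ over $k'\in I'_1$ has density at least $\psi(k)$ whenever $0\le k'-k\le s_1$. Apply the one-dimensional bound to the sets $\{\psi>y\}$ and integrate over $y\in[0,1]$. With $k_1,k_2$ independent and uniform on $I_1$, we find that the density of $J'$ is at least
\[
 \EE\,\psi(k_1)+\frac\kappa4\,\EE\,|\psi(k_1)-\psi(k_2)|.
\]
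The first term equals $\phi(x)-\frac\kappa3\Var x(k_1)$. Since $\phi'\ge2/3$ on $[0,1]$, the second term is at least $\frac\kappa6\,\EE(x(k_1)-x(k_2))^2=\frac\kappa3\Var x(k_1)$.
\end{proof}

\begin{proposition}\label{prop-expansion}
Let $G$ be a coherent sheaf on $Y$ such that $g_*G$ is locally free of rank $e$. For every $\eta>0$ there is a $\gamma\in(0,1)$ with the following property. Let $z'$ be large, put $s_j=\lfloor|z_j'|/(2n)\rfloor$, and let $S=H^0(Y,\OO_Y(s))$. If $K\subset\HH(G,z'-s)$ satisfies $\delta(SK)\le1-\eta$, then
\[
 \delta(K)\le(1-\gamma)\,\delta(SK).
\]
\end{proposition}

\begin{proof}
Put $z=z'-s$. The pair $(z,s)$ is compatible. We use Lemma~\ref{lem-boxes} with $\kappa=1/(3n)$.

{\bf Step 1.} Suppose that $\delta(K)\le1/(3e)$. Apply \eqref{eq-pieces} to $\cV=g_*G$. Each piece $K_l$ has density at most $1/2$. By \eqref{eq-leading} and Lemma~\ref{lem-boxes}, multiplication by $H^0(P,\OO(s))\subset S$ multiplies the density of each piece by at least $1+\kappa/6$. Hence $\delta(SK)\ge(1+\kappa/6-o(1))\delta(K)$, which suffices.

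{\bf Step 2.} We claim that every $K$ satisfies
\begin{equation}\label{eq-macro}
 \delta(SK)\ge\phi(\delta(K))-o(1).
\end{equation}
This will finish the proof. Indeed, suppose that $\delta(K)>1/(3e)$ and $\delta(SK)\le1-\eta$. Then \eqref{eq-macro} gives first $\delta(K)\le1-\eta/2$, and then $\delta(SK)-\delta(K)\ge\kappa\eta/(18e)-o(1)$.

To prove \eqref{eq-macro}, we define leading exponents along a flag in $Y$, adapting Okounkov's construction \cite{Okounkov} to higher cohomology. Let $x$ be the section of $\OO(\bfe_1)$ defining $Y'=g^{-1}(\{0\}\times(\PP^1)^{n-1})$, and write $\hat z=(z_2,\dots,z_n)$. By Lemma~\ref{lem-purity}, there is a constant $c$ such that, whenever all $|z_j|\ge c$, we have exact sequences
\begin{align*}
 0&\to\HH(G,z-\bfe_1)\xrightarrow{\,x\,}\HH(G,z)\to\HH(G|_{Y'},\hat z)\to0&&(z_1>0),\\
 0&\to\HH(G|_{Y'},\hat z)\to\HH(G,z)\xrightarrow{\,x\,}\HH(G,z+\bfe_1)\to0&&(z_1<0),
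\end{align*}
and the same holds for $\OO_Y$. If $z_1>0$, put $\Delta^\circ(z_1)=[0,z_1-c]$ and $\Fil^k=x^k\HH(G,z-k\bfe_1)$. If $z_1<0$, put $\Delta^\circ(z_1)=[z_1+c,-1]$ and let $\Fil^k$, for $k\le0$, be the kernel of $x^{-k}$ on $\HH(G,z)$. The sequences identify $\gr^k=\Fil^k/\Fil^{k+1}$ with $\HH(G|_{Y'},\hat z)$ for $k\in\Delta^\circ(z_1)$. The identification is division by $x^k$ followed by restriction in the first case, and multiplication by $x^{-k-1}$ in the second.

For $l\in\Delta^\circ(s_1)$, every element of $S'=H^0(Y',\OO(\hat s))$ lifts to a section $\sigma$ of $\OO_Y(s-l\bfe_1)$. If $k+l\in\Delta^\circ(z_1')$, then $x^l\sigma\in S$ maps $\Fil^k$ to $\Fil^{k+l}$, and it acts on the graded pieces as multiplication by $\sigma|_{Y'}$. Thus
\[
 \gr^{k+l}(SK)\supset S'\cdot\gr^kK.
\]

Repeat this construction on $Y'$, and continue until the curve $Y_1$ is reached. This curve is integral of degree $e$ over $\PP^1$, so $G|_{Y_1}$ is torsion-free of rank one. Make the same construction once more, with a smooth point of $Y_1$ as the divisor. The two exact sequences remain valid, because a torsion-free sheaf of rank one on $Y_1$ has no $H^1$ if its degree is sufficiently positive and no $H^0$ if its degree is sufficiently negative. After enlarging $c$, the graded pieces at this last stage are one-dimensional and are indexed by $\Delta^\circ(ez_n)$.

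We have produced a chain of subspaces of $\HH(G,z)$ with distinguished one-dimensional steps, indexed by the box
\[
 \Delta^\circ(z)=\Delta^\circ(z_1)\times\dots\times\Delta^\circ(z_{n-1})\times\Delta^\circ(ez_n).
\]
By Lemma~\ref{lem-purity}, these steps account for all but a fraction $o(1)$ of the dimension. So the set $J^\circ(K)$ of steps at which $K$ has a nonzero graded piece has density $\delta(K)+o(1)$. By construction,
\[
 J^\circ(SK)\supset(J^\circ(K)+\Delta^\circ(s))\cap\Delta^\circ(z').
\]
Apply Lemma~\ref{lem-boxes} to the box $\Delta^\circ(z)$ and the translations in $\Delta^\circ(s)$. The resulting intervals $I_j'$ differ from the sides of $\Delta^\circ(z')$ by $c$ elements each. This gives \eqref{eq-macro}.
\end{proof}

\section{Constructing an extension with invertible connecting maps}\label{sec-extension}
We keep the data of Notation~\ref{not-residue} and Proposition~\ref{prop-numerical}. Our goal is to show that a general extension \eqref{eq-extension} has no cohomology at the $n$ required twists.

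\subsection{A criterion for invertibility}
Let $T\otimes U\to V$ be a linear map of finite-dimensional vector spaces. For $u\in U$, put
\[
 \Ann(u)=\{\tau\in T:\tau u=0\},\qquad K(u)=\{u'\in U:\Ann(u)\,u'\subset Tu\}.
\]
We use the same notation for the transposed map $T\otimes V^\vee\to U^\vee$. The next lemma combines an incidence count, in the spirit of Hochster and Laksov \cite{HL}, with the standard description of the tangent spaces of determinantal varieties.

\begin{lemma}\label{lem-criterion}
Suppose that $\dim U=\dim V=D$ and that no element of $T$ acts as an isomorphism. Then there are $u\in U$ and $\lambda\in V^\vee$ such that
\begin{enumerate}
\item $\dim K(u)>\dim Tu$,
\item $\dim K(\lambda)>\dim T\lambda$,
\item $\dim\Ann(u)\lambda<D-\dim Tu$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a linear map of rank $k$, the tangent space to the scheme of maps of rank at most $k$ consists of the maps sending its kernel into its image. Regard $u\in U$ as a map $T\to V$. If $\dim Tu=k$, then $K(u)$ is the Zariski tangent space at $u$ of the locus in $U$ where the rank is at most $k$. Hence the cone of nonzero $u$ with $\dim Tu=k$ and $\dim K(u)\le k$ has dimension at most $k$. The pairs $(\tau,[u])$ with $u$ in this cone and $\tau u=0$ form a set of dimension at most $(k-1)+(\dim T-k)<\dim T$. So for general $\tau$, every nonzero $u\in\ker\tau$ satisfies (1). Likewise, every nonzero $\lambda$ vanishing on the image of $\tau$ satisfies (2). Choose such $u$ and $\lambda$.

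A general $\tau$ has the largest rank occurring in $T$, so every element of $T$ sends $\ker\tau$ into the image of $\tau$. Thus $\lambda$ vanishes on $Tu$, and therefore on $\Ann(u)K(u)$. In other words, $\Ann(u)\lambda\subset U^\vee$ annihilates $K(u)$. Now (3) follows from (1).
\end{proof}

\subsection{The connecting maps}
Fix $i\in\{1,\dots,n\}$. Put $i'=i-1$ if $i>1$, and $i'=n$ if $i=1$. Let $\cN=f^*\OO_X(-i\bar mH)$, so that $f^*\OO_X(-imH)=\cN(-iM\one)$. Fix an inclusion $F\subset\OO_Y(c\one)^{\oplus h}$ as in Remark~\ref{rem-embedF}, with $c=h=0$ if $F=0$. Set
\[
 z^0=\bfb^0+(c-iM)\one,\qquad z^\alpha=\bfb^\alpha-iM\one\quad(\alpha\ge1),\qquad v=\bfa-iM\one,
\]
and let $w^\alpha=v-z^\alpha$. From now on, asymptotic notation refers to $M\to\infty$. We have
\begin{align*}
 z^\alpha&=(1-i,\,2-i,\dots,n-i)M+o(M),\\
 v&=(2-i,\dots,n-i,\,1-i)M+o(M),\\
 w^\alpha&=(1,\dots,1,\,1-n)M+o(M).
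\end{align*}
The coordinates of size $o(M)$ are $z^0_i\sim\theta_0$, $z_i^\alpha\sim\theta$ for $\alpha\ge1$, and $v_{i'}\sim-(R-1)\theta$. Thus all these vectors are large, $\iota(z^\alpha)=i-1$ and $\iota(v)=i$. The pair $(z^\alpha,w^\alpha)$ is compatible, since the signs of $(z_j^\alpha,w_j^\alpha,v_j)$ are $(-,+,-)$ for $j<i$, $(+,+,+)$ for $i\le j<n$, and $(+,-,-)$ for $j=n$.

Tensor \eqref{eq-extension} with $f^*\OO_X(-imH)$. By Lemma~\ref{lem-purity}, the quotient has cohomology only in degree $i-1$ and the subsheaf only in degree $i$. The two groups are
\[
 U=U_0\oplus\dots\oplus U_{R-1}\qquad\text{and}\qquad V=\HH(\cN,v),
\]
where $U_\alpha=\HH(\cN,z^\alpha)$ for $\alpha\ge1$ and $U_0\subset\HH(\cN,z^0)^{\oplus h}$. Since $\Pi_{r,m}(-im)=0$, they have the same dimension $D$, which is of order $\theta M^{n-1}$. Moreover,
\[
 \dim\HH(\cN,z^0)=o(D)\qquad\text{and}\qquad\dim U_\alpha\sim D/(R-1)\quad(\alpha\ge1).
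\]

Let $T_\alpha=\HH(\OO_Y,w^\alpha)=H^1(Y,\OO_Y(w^\alpha))$ and $T=T_0^{\oplus h}\oplus T_1\oplus\dots\oplus T_{R-1}$. Using the inclusion of $F$, each element of $T$ defines an extension \eqref{eq-extension}. Its connecting map $U\to V$ is the cup product. The space $T$ does not depend on $i$. By Serre duality, $V^\vee=\HH(\cN^\vee\otimes\omega_Y,-v)$ and $U_\alpha^\vee=\HH(\cN^\vee\otimes\omega_Y,-z^\alpha)$ for $\alpha\ge1$, and the transposed maps are again cup products up to sign. Both $g_*\cN$ and $g_*(\cN^\vee\otimes\omega_Y)$ are locally free of rank $e$.

In the next two lemmas, annihilators are taken in the relevant summand $T_\alpha$.

\begin{lemma}\label{lem-small}
Let $(G,z,z')$ be one of the triples $(\cN,z^\alpha,v)$ and $(\cN^\vee\otimes\omega_Y,-v,-z^\alpha)$. For every $\eta>0$ there is a $\gamma>0$ such that the following holds for $M\gg0$. Let $u\in\HH(G,z)$, and let $K\subset\HH(G,z)$ and $W\subset\HH(G,z')$ be subspaces with
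\[
 T_\alpha u\subset W,\qquad\Ann(u)K\subset W,\qquad\delta(W)\le1-\eta.
\]
Then $\delta(K)\le(1-\gamma)\delta(W)$.
\end{lemma}

\begin{proof}
Take $s$, $S$ and a constant $\gamma'$ for $z'$ and $\eta$ from Proposition~\ref{prop-expansion}. Since $s_j\le M/2$, the vectors $w^\alpha-s$ and $z'-s$ have the same signs as $w^\alpha$ and $z'$. So $(z,w^\alpha-s)$ and $(w^\alpha-s,s)$ are compatible. The space $T'=\HH(\OO_P,w^\alpha-s)$ has dimension of order $M^n$, whereas $\dim\HH(G,z'-s)=o(M^n)$.

We have $S(T'u)\subset W$, so $\delta(T'u)\le\delta(W)$ by Proposition~\ref{prop-expansion}. Hence the annihilator $A$ of $u$ in $T'$ satisfies
\[
 1-\delta(A)=\frac{\dim T'u}{\dim T'}\le o(1)\,\delta(W).
\]
Since $SA\subset\Ann(u)$, we also have $S(AK)\subset W$. Thus $\delta(AK)\le(1-\gamma')\delta(W)$. Lemma~\ref{lem-robust} now gives $\delta(K)\le(1-\gamma'+o(1))\delta(W)$, and we take $\gamma=\gamma'/2$.
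\end{proof}

\begin{lemma}\label{lem-large}
There is a constant $C\ge1$ such that, uniformly in $u\in U_1$ and $\lambda\in V^\vee$,
\[
 \delta(T_1\lambda)\le C\,\delta(\Ann(u)\lambda)+o(1).
\]
\end{lemma}

\begin{proof}
Write $z=z^1$ and $w=w^1$. Define a decomposition $w=w'+w''$ by
\[
 w_i'=\theta,\qquad w''_{i'}=\theta,\qquad w_j''=\lfloor M/2\rfloor\quad(j\ne i,i').
\]
All coordinates of $w'$ and $w''$ other than $w'_i$ and $w''_{i'}$ have order $M$. Consider the intermediate multidegree $y=z+w'=v-w''$. Its coordinates $y_i>0$ and $y_{i'}<0$ have order $\theta$, and each other coordinate has order $M$ and the sign of $v_j$. Comparing signs shows that the pairs $(w',w'')$, $(z,w')$, $(-v,w'')$ and $(-y,w')$ are compatible. Put $T'=\HH(\OO_P,w')$ and $T''=\HH(\OO_P,w'')$.

The dimension of $T'$ has order $\theta M^{n-1}$, while that of $\HH(\cN,y)$ has order $\theta^2M^{n-2}$. So the annihilator $A$ of $u$ in $T'$ has density $1-o(1)$. Since $T''A\subset\Ann(u)$, Lemma~\ref{lem-robust} applied to $T''\lambda\subset\HH(\cN^\vee\otimes\omega_Y,-y)$ gives
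\[
 \delta(T''\lambda)\le\delta(\Ann(u)\lambda)+o(1).
\]

It remains to show that $\delta(T_1\lambda)\le C\delta(T''\lambda)$. Fix a surjection $\OO_P(-c'\one)^{\oplus h'}\to g_*\OO_Y$. By Lemma~\ref{lem-purity}, $T_1$ is a quotient of $\HH(\OO_P,w-c'\one)^{\oplus h'}$. The box $\Delta(w-c'\one)$ is covered by translates of $\Delta(w'')$ by elements of $\Delta(w'-c'\one)$. We need $O(M/\theta)$ translates in the coordinate $i'$ and a bounded number in each other coordinate. Therefore $T_1$ is a sum of $O(M/\theta)$ subspaces $\tau T''$ with $\tau\in\HH(\OO_Y,w')$, and
\[
 \dim T_1\lambda\le O(M/\theta)\dim T''\lambda.
\]
The ratio of the dimensions of the two ambient spaces also has order $M/\theta$. This proves the required inequality.
\end{proof}

\begin{proposition}\label{prop-isom}
For $M\gg0$, a general element of $T$ induces an isomorphism $U\to V$.
\end{proposition}

\begin{proof}
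Let $C$ be the constant of Lemma~\ref{lem-large} and put $\eta=1/(3CR)$. Choose one $\gamma$ for this $\eta$ and all the triples in Lemma~\ref{lem-small}. Invertibility is an open condition. If the proposition fails for a large $M$, we may therefore take $u=(u_0,\dots,u_{R-1})$ and $\lambda$ as in Lemma~\ref{lem-criterion}.

{\bf Step 1.} We show that $\delta(Tu)>1-\eta$. Suppose not. For $\alpha\ge1$, let $K_\alpha$ be the projection of $K(u)$ to $U_\alpha$. The annihilator of $u_\alpha$ in $T_\alpha$ is contained in $\Ann(u)$, so it maps $K_\alpha$ into $Tu$. Lemma~\ref{lem-small} with $W=Tu$ gives $\delta(K_\alpha)\le(1-\gamma)\delta(Tu)$. The same argument applies to each of the $h$ projections of $K(u)$ to $\HH(\cN,z^0)$. Hence
\[
 \dim K(u)\le(1-\gamma)\,\delta(Tu)\,(D+o(D))\le\dim Tu,
\]
contrary to Lemma~\ref{lem-criterion}(1).

{\bf Step 2.} We show that $\delta(T_\alpha\lambda)>1/2$ for all $\alpha\ge1$. Choose $\alpha\ge1$ for which $x=\delta(T_\alpha\lambda)$ is smallest, and suppose that $x\le1/2$. The annihilator of $\lambda$ in $T_\alpha$ maps $K(\lambda)$ into $T\lambda\cap U_\alpha^\vee=T_\alpha\lambda$. By Lemma~\ref{lem-small},
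\[
 \dim K(\lambda)\le(1-\gamma)xD\le x(D-\dim U_0)\le\dim T\lambda,
\]
contrary to Lemma~\ref{lem-criterion}(2).

{\bf Step 3.} By Step 2 and Lemma~\ref{lem-large}, the subspace $\Ann(u_1)\lambda\subset U_1^\vee$ has density at least $1/(3C)$. It is contained in $\Ann(u)\lambda$, and $\dim U_1\ge D/R$. Together with Step 1, this gives
\[
 \dim\Ann(u)\lambda\ge\eta D>D-\dim Tu,
\]
contrary to Lemma~\ref{lem-criterion}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Fix $r$ and $\bar m$ as in Notation~\ref{not-residue}, and let $M\gg0$. By Proposition~\ref{prop-isom}, a general element of $T$ gives an extension \eqref{eq-extension} whose connecting map is invertible for every $i\in\{1,\dots,n\}$. Then $E\otimes f^*\OO_X(-imH)$ has no cohomology for these $i$. Since $f$ is finite, the same is true of $(f_*E)(-imH)$. By Proposition~\ref{prop-numerical}, $f_*E$ is an Ulrich bundle of rank $r$ for $mH$.

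There are finitely many residues $\bar m$, so rank $r$ occurs for all $m\gg0$. The ranks allowed in Notation~\ref{not-residue} form a finitely generated semigroup, and direct sums of Ulrich bundles are Ulrich. Hence one bound $m_0$ serves for all of them. This proves both parts.
\end{proof}

\section{Necessity of the divisibility condition}\label{sec-sharp}
We finish by constructing the example of Theorem~\ref{thm-sharp}. The Chern character identifies $K^0(\PP^{n-1})$ with the subring $\mathcal K=\ZZ[y]/(y^n)$ of $\QQ[x]/(x^n)$, where $x$ is the hyperplane class and $y=1-\exp(-x)$.

\begin{lemma}\label{lem-gregory}
If $r$ is an integer and $r/\td(x)\in\mathcal K$, then $\mu_{n-1}$ divides $r$.
\end{lemma}

\begin{proof}
Fix a prime $p$ and let $k=\lfloor(n-1)/(p-1)\rfloor$. By \eqref{eq-todd}, the coefficient of $y^{k(p-1)}$ in $1/\td(x)$ is
\[
 \sum\frac{(-1)^l}{(d_1+1)\cdots(d_l+1)},
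\]
summed over all sequences of positive integers $d_1,\dots,d_l$ with sum $k(p-1)$. For $d\ge1$ we have $v_p(d+1)\le d/(p-1)$, with equality only if $d=p-1$. So exactly one term has $p$-adic valuation $-k$, and all others have larger valuation. Hence $p^k$ divides $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
Expand $\td(mx)-1$ and $\td(x)^m-1$ in powers of $y$. The coefficients are rational polynomials in $m$ that vanish at $m=0$. So there is an integer $N>n$ such that $\td(mx)$ and $\td(x)^m$ are units of $\mathcal K$ whenever $N$ divides $m$.

Let $C\subset\PP^{N-n+1}$ be a smooth complete intersection of $N-n$ hypersurfaces of degree $N$, and let $X\subset\PP^N$ be the cone over $C$ with vertex $\PP^{n-2}$. It is an integral complete intersection of dimension $n$ that is smooth in codimension one, hence normal. With $H$ the hyperplane class, we have $\td(T_X)=\td(H)^{N+1}\td(NH)^{n-N}$.

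Let $N$ divide $m$, and let $E$ be an Ulrich bundle of rank $r$ for $mH$. The rulings of $X$ are linear spaces $\PP^{n-1}$ parametrized by the connected curve $C$. So the restrictions of $E$ to the rulings all have the same Chern character $\psi\in\mathcal K$. A general hyperplane through the vertex meets $X$ in $\deg X$ rulings. For $j\ge1$, we can therefore compute the coefficient of $t^j$ in \eqref{eq-RR} and in \eqref{eq-ulrichpoly} on a ruling. Comparing these coefficients for $1\le j\le n$ gives
\[
 \psi\cdot\td(x)^{N+1}\td(Nx)^{n-N}=r\,\td(mx)^{n+1}\qquad\text{in }\QQ[x]/(x^n).
\]
The factors $\td(x)^N$, $\td(Nx)$ and $\td(mx)$ are units of $\mathcal K$. Hence $r/\td(x)\in\mathcal K$, and Lemma~\ref{lem-gregory} shows that $\mu_{n-1}$ divides $r$.
\end{proof}

\begin{thebibliography}{IMW22}

\bibitem[Ang26]{Anghel}
C.~Anghel, \emph{Smooth counterexamples to the Eisenbud--Schreyer--Weyman Ulrich existence problem},
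preprint (2026), arXiv:2609.02718.

\bibitem[Bea18]{Beauville}
A.~Beauville, \emph{An introduction to Ulrich bundles},
Eur. J. Math. \textbf{4} (2018), no.~1, 26--36.

\bibitem[CH20]{CH}
I.~Coskun and J.~Huizenga, \emph{Brill--Noether problems, Ulrich bundles and the cohomology of moduli spaces of sheaves},
Mat. Contemp. \textbf{47} (2020), 21--72.

\bibitem[CN26]{CN}
I.~Coskun and H.~Nuer, \emph{Ulrich bundles exist for sufficiently large multiples of any polarization},
arXiv preprint (November 2026).

\bibitem[Eis95]{Eisenbud}
D.~Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry},
Graduate Texts in Mathematics, vol.~150, Springer, New York, 1995.

\bibitem[ES03]{ES03}
D.~Eisenbud and F.-O.~Schreyer, \emph{Resultants and Chow forms via exterior syzygies},
with an appendix by J.~Weyman, J. Amer. Math. Soc. \textbf{16} (2003), no.~3, 537--579.

\bibitem[ES09]{ES09}
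D.~Eisenbud and F.-O.~Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles},
J. Amer. Math. Soc. \textbf{22} (2009), no.~3, 859--888.

\bibitem[FP24]{FP}
D.~Faenzi and V.~Pretti, \emph{Ulrich ranks of Veronese varieties and equivariant instantons},
preprint (2024), arXiv:2405.12574.

\bibitem[Ful98]{Fulton}
W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, Berlin, 1998.

\bibitem[GH85]{GH}
P.~Griffiths and J.~Harris, \emph{On the Noether--Lefschetz theorem and some remarks on codimension-two cycles},
Math. Ann. \textbf{271} (1985), 31--51.

\bibitem[Han72]{Hanson}
D.~Hanson, \emph{On the product of the primes},
Canad. Math. Bull. \textbf{15} (1972), 33--37.

\bibitem[Hir66]{Hirzebruch}
F.~Hirzebruch, \emph{Topological methods in algebraic geometry}, 3rd ed., Springer, New York, 1966.

\bibitem[HL87]{HL}
M.~Hochster and D.~Laksov, \emph{The linear syzygies of generic forms},
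Comm. Algebra \textbf{15} (1987), 227--239.

\bibitem[IMW22]{IMW}
S.~B.~Iyengar, L.~Ma, and M.~E.~Walker, \emph{Multiplicities and Betti numbers in local algebra via lim Ulrich points},
Algebra Number Theory \textbf{16} (2022), 1213--1257.

\bibitem[Jou83]{Jouanolou}
J.-P.~Jouanolou, \emph{Th\'eor\`emes de Bertini et applications},
Progress in Mathematics, vol.~42, Birkh\"auser, Boston, 1983.

\bibitem[Kle74]{Kleiman}
S.~L.~Kleiman, \emph{The transversality of a general translate},
Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[Lop26]{Lopez}
A.~F.~Lopez, \emph{On the existence of smooth varieties of any dimension carrying no Ulrich bundles for some very ample line bundle},
preprint (2026), arXiv:2609.06678.

\bibitem[LR24]{LR}
A.~F.~Lopez and D.~Raychaudhury, \emph{Non-existence of low rank Ulrich bundles on Veronese varieties},
preprint (2024), arXiv:2406.08162.

\bibitem[Oko96]{Okounkov}
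A.~Okounkov, \emph{Brunn--Minkowski inequality for multiplicities},
Invent. Math. \textbf{125} (1996), 405--411.

\bibitem[Pin26]{Pine}
J.~Pine, \emph{Existence of Ulrich bundles on polarized surfaces and weakly Ulrich bundles on polarized varieties in positive characteristic},
preprint (2026), arXiv:2610.28456.

\bibitem[Pre26a]{Kobs}
\emph{A K-theory obstruction to ranks of Ulrich bundles},
preprint (2026), arXiv:2612.10140.

\bibitem[Pre26b]{CIbound}
\emph{A lower bound on the Ulrich complexity of some complete intersections},
preprint (2026), arXiv:2612.13195.

\end{thebibliography}
\end{document}
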